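\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\sK}{\mathscr K}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hyp}[1]{\textup{\textbf{(#1)}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title[Spectral and Spatial Delocalization]{Quantum Ergodicity on Graphs: the Equivalence of Spectral and Spatial Delocalization}
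\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators on finite graphs that converge locally to a random tree. For expanders, we prove that absolutely continuous spectrum of the limit is enough for quantum ergodicity. This removes the moment condition on the Green function from the theorem of Anantharaman and Sabri, along with their restrictions on the degrees and the potential. The result holds in shrinking windows around almost every energy, uniformly in the observable. In this form it has a converse: the eigenfunctions equidistribute towards a measure comparable to the uniform one if and only if the limiting spectrum is absolutely continuous and sets of macroscopic size expand. For independent random potentials and observables independent of the disorder, we also prove quantum ergodicity when the limit is not a tree.
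\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
What does the spectral type of an infinite graph say about the eigenfunctions of the finite graphs that approximate it? Two properties have to be compared:
\begin{itemize}
\item \emph{spectral delocalization:} the infinite system has only absolutely continuous spectrum in a given set of energies;
\item \emph{spatial delocalization:} at these energies, most eigenfunctions of the finite systems are distributed according to a common measure, which is spread over the whole graph.
\end{itemize}

For expanders converging to a random tree, Anantharaman and Sabri \cite{AS} deduced the second property from a strengthening of the first. Their hypothesis \hyp{Green} requires the imaginary parts of the Green functions of the branches to have inverse moments of all orders, uniformly up to the real axis. It fails as soon as the tree has leaves. They also require bounded potentials, and degrees between $3$ and a fixed constant.

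We show that these conditions can all be dropped and that the expansion hypothesis can be weakened. The hypotheses that remain turn out to be necessary.

\subsection{The results}
Let $G_N$ be a simple graph whose vertex set $V_N$ has $N$ elements. Let $\mathcal A_N$ be its adjacency matrix, let $W_N:V_N\to\R$, and put $H_N=\mathcal A_N+W_N$. We fix any orthonormal eigenbasis $(\psi_j)_{j=1}^N$ of $H_N$, real or complex, with eigenvalues $\lambda_j$. Our first assumption refers to Benjamini--Schramm convergence (see Appendix~\ref{s:app}).

\medskip
\hyp{BSCT} The local weak limit $\IP$ of $(G_N,W_N)$ exists and is the law of a locally finite rooted tree $(\cT,o)$ with a real potential $W$.
\medskip

No bound is placed on the degrees or on $W$. The operator $\cH=\mathcal A+W$ on $\ell^2(\cT)$ is almost surely essentially self-adjoint (Lemma~\ref{l:conv}). We write $\cG^\gamma=(\cH-\gamma)^{-1}$, we denote by $\mu_o$ the spectral measure of $\delta_o$, and we let $\rho=\IE\mu_o$ be the density of states.

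For $\Lambda\subset V_N$, let $\partial\Lambda$ be the set of vertices outside $\Lambda$ with a neighbour in $\Lambda$.

\medskip
\hyp{AEXP} For each $\alpha>0$ there is $c(\alpha)>0$ such that, for all large $N$, every $\Lambda\subset V_N$ with $\alpha N\le|\Lambda|\le(1-\alpha)N$ satisfies $|\partial\Lambda|\ge c(\alpha)N$.
\medskip

This is a form of the \emph{asymptotic expansion} of \cite{LNSZ}. For bounded degrees it follows from a spectral gap. It allows bipartite graphs and imposes nothing on sets of size $o(N)$.

Our observables form the class $\sK_R$ of operators $K$ with $\|K\|\le1$ and $K(x,y)=0$ whenever $d(x,y)>R$. For $\gamma=E+i\eta$ with $\eta>0$, put $D_N^\gamma=\Im(H_N-\gamma)^{-1}$ and
\begin{equation}\label{e:av}
w_j=\frac{\eta^2}{(\lambda_j-E)^2+\eta^2},\qquad
\la K\ra_\gamma=\frac{\tr(KD_N^\gamma)}{\tr D_N^\gamma}=\frac{\sum_jw_j\la\psi_j,K\psi_j\ra}{\sum_jw_j}.
\end{equation}

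\begin{thm}\label{t:interval}
Assume \hyp{BSCT} and \hyp{AEXP}. Let $I$ be a closed interval in which $\cH$ almost surely has purely absolutely continuous spectrum. Then for every $R$,
\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\ \sup_{K\in\sK_R}\ \frac1N\sum_{\lambda_j\in I}\big|\la\psi_j,K\psi_j\ra-\la K\ra_{\lambda_j+i\eta}\big|^2=0.
\]
\end{thm}

This contains \cite[Theorems 1.1 and 1.3]{AS}, because \hyp{Green} implies purely absolutely continuous spectrum. The averages in \cite{AS} are defined with the Green function of the universal cover of $G_N$. In their bounded setting, polynomial approximation of the resolvent shows that these averages differ from \eqref{e:av} by $o(1)$ as $N\to\infty$ with $\eta$ fixed, uniformly in $K$ and in bounded $E$.

Theorem~\ref{t:interval} follows from a statement at a single energy. Define the \emph{quantum variance}
\begin{equation}\label{e:var}
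\Var_\gamma(K)=\frac{\sum_{j,k}w_jw_k\big|\la\psi_j,K\psi_k\ra-\delta_{jk}\la K\ra_\gamma\big|^2}{\sum_jw_j}.
\end{equation}
It does not depend on the eigenbasis. Since $w_j\ge1/2$ when $|\lambda_j-E|\le\eta$, it controls both the diagonal and the off-diagonal matrix elements in that window. We say that $(H_N)$ is \emph{spatially delocalized at $E$} if the following two properties hold.

\medskip
\hyp{QE} For every $R$, $\ \lim_{\eta\downarrow0}\limsup_{N\to\infty}\sup_{K\in\sK_R}\Var_{E+i\eta}(K)=0$.

\medskip
\hyp{UNI} For every $\eps>0$ there is $\delta>0$ such that, for all small $\eta$, all $N\ge N(\eps,\eta)$ and all $\Lambda\subset V_N$,
\[
|\Lambda|\le\delta N\ \Longrightarrow\ \la\one_\Lambda\ra_{E+i\eta}\le\eps,\qquad
\la\one_\Lambda\ra_{E+i\eta}\le\delta\ \Longrightarrow\ |\Lambda|\le\eps N.
\]

The first property says that eigenfunctions near $E$ follow the probability measure $\Lambda\mapsto\la\one_\Lambda\ra_{E+i\eta}$. The second says that this measure has the same negligible sets as the uniform one.

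For a finite set $F\subset\cT$, let $\cG_F^\gamma$ be the resolvent of $\cH$ restricted to $\cT\setminus F$. Call $E$ \emph{regular} if, almost surely, the limit $\cG_F^{E+i0}(x,x)$ exists in $\C\setminus\{0\}$ for all finite $F$ and all $x\notin F$. Lebesgue-almost every energy is regular (Lemma~\ref{l:bv}). Absolute continuity at a single energy takes the following form.

\medskip
\hyp{AC} The energy $E$ is regular, and
\[
\lim_{\eta\downarrow0}\IE\Im\cG^{E+i\eta}(o,o)=\IE\Im\cG^{E+i0}(o,o)\in(0,\infty).
\]

\begin{thm}\label{t:energy}
Assume \hyp{BSCT} and \hyp{AEXP}. Then $(H_N)$ is spatially delocalized at every energy satisfying \hyp{AC}. The rate of convergence in $\eta$ in \hyp{QE} depends only on $\IP$, $c(\cdot)$, $E$ and $R$.
\end{thm}

The next theorem shows that the spectral and expansion hypotheses are both optimal.

\begin{thm}\label{t:iff}
Assume \hyp{BSCT}, and let $I$ be a Borel set with $\rho(I)>0$. The following are equivalent:
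\begin{enumerate}[\rm(i)]
\item \hyp{AEXP} holds, and $\cH$ almost surely has purely absolutely continuous spectrum in $I$;
\item $(H_N)$ is spatially delocalized at $\rho$-almost every $E\in I$.
\end{enumerate}
\end{thm}

It remains to ask whether the limit has to be a tree. This hypothesis cannot simply be deleted. McKenzie \cite{McK} showed that quantum ergodicity fails for the product of a regular expander of large girth with a $4$-cycle, although the limiting spectrum is absolutely continuous. However, independent disorder can take the place of the tree structure. Call a random rooted graph \emph{ergodic} if every event that does not depend on the root has probability $0$ or $1$. Under \hyp{AEXP}, every local weak limit is ergodic (Lemma~\ref{l:exp}).

\begin{thm}\label{t:loops}
Let $K_N\in\sK_R$. Suppose that $(G_N,W_N,K_N)$ has an ergodic local weak limit $(G,o,W,K)$, where $G$ is any locally finite graph. Suppose that, given $(G,o,K)$, the values $W(x)$ are i.i.d.\ with a fixed non-atomic law. If $\cH=\mathcal A+W$ almost surely has purely absolutely continuous spectrum in a closed interval $I$, then
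\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\lambda_j\in I}\big|\la\psi_j,K_N\psi_j\ra-\la K_N\ra_{\lambda_j+i\eta}\big|^2=0.
\]
\end{thm}

The condition on $W$ holds almost surely if $(G_N,K_N)$ is a deterministic convergent sequence of bounded degree and $W_N$ is sampled i.i.d.\ from a non-atomic law. Intervals of purely absolutely continuous spectrum for such models are provided by \cite{KS} on products of a tree with a finite graph, and by \cite{BO} on a hyperbolic lattice.

\subsection{Case of the Anderson model and of sparse random graphs}
For the Anderson model on regular expanders, quantum ergodicity was obtained in \cite{AS,AS2} for weak bounded disorder, inside the unperturbed band. We obtain it throughout the absolutely continuous spectrum, at any disorder.

\begin{cor}\label{c:and}
Let $(G_N)$ be $(q+1)$-regular graphs that satisfy \hyp{AEXP} and converge locally to the regular tree. Let the $W_N(x)$ be i.i.d.\ with a fixed bounded density. Almost surely, $(H_N)$ is spatially delocalized at every regular $E$ such that $\IP(\Im\cG^{E+i0}(o,o)>0)>0$.
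\end{cor}

Unbounded potentials are allowed. The corollary therefore covers the resonant regime of Aizenman and Warzel \cite{AW}, and almost every energy of the delocalized phase up to the mobility edges of Aggarwal and Lopatto \cite{AgL}.

Theorem~\ref{t:energy} also applies when the limit has dense point spectrum, a situation raised in \cite[\S1.5]{AS} in connection with percolation.

\begin{cor}\label{c:er}
Let $\eps>0$ and let $d$ be a large enough constant. For the adjacency matrix of the giant component of the Erd\H os--R\'enyi graph $G(n,d/n)$, there is a Borel set $B$ with $\rho(B)\ge1-\eps$ on which \hyp{QE} and \hyp{UNI} hold, the limits $n\to\infty$ being taken in probability.
\end{cor}

\subsection{Relation with previous work}
Quantum ergodicity on large graphs was first proved in the regular case \cite{ALM}. The closest earlier result to ours is \cite{AS}. Its hypothesis \hyp{Green} can be relaxed to finitely many inverse moments, and Arras and Bordenave verified this weaker form for a class of Galton--Watson trees without leaves; see \cite{AS3,AB}.

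Bordenave, Letrouit and Sabri \cite{BLS} control off-diagonal terms in shrinking windows for Schreier graphs and coverings. They assume two-sided bounds on the spectral density. To treat all observables they also use strong convergence, the rapid decay property and a fourth-moment bound on the resolvent. They allow deterministic limits other than trees, and two distinct energies; Theorem~\ref{t:energy} does not address these cases. Liu and Lopatto \cite{LL} locate a mobility edge for Gaussian disorder on random regular graphs of large degree. Their criterion concerns the eigenfunction mass averaged over a window, so it is related to \hyp{UNI} rather than \hyp{QE}. For one-dimensional quantum walks, Kumar and Sabri \cite{KuS} prove an equivalence between absolute continuity and a form of ergodicity.

Several ideas below come from earlier work. The stationary non-backtracking chain of Section~\ref{s:liou}, and its version with phases, were found in \cite{AS}. The use of time averages, and of near-diagonal terms to obtain a converse, goes back to Sunada \cite{Su} and Zelditch \cite{Z}. Inequality \eqref{e:kac} is the mechanism behind Kac's theorem on the simplicity of singular spectrum \cite{Kac}. The comparison of cyclic subspaces in Section~\ref{s:loops} is in the spirit of Jak\v si\'c and Last \cite{JL}.

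Our arguments give no explicit rate. We do not know whether \hyp{UNI} can be omitted from Theorem~\ref{t:iff}(ii), or whether Theorem~\ref{t:loops} extends to observables that depend arbitrarily on the disorder.

\subsection{Outline of the proof}
In \cite{AS}, moment bounds serve to estimate the mixing rate of a Markov chain uniformly near the real axis. We pass instead to a limit on the real axis, where a qualitative statement is enough.

\textbf{Step 1.} At an energy satisfying \hyp{AC}, the branches through which a wave can escape keep splitting (Section~\ref{s:open}).

\textbf{Step 2.} Bounded harmonic functions of the chain are constant, and they vanish when phases are inserted (Section~\ref{s:liou}). The stationary measure has mass at most $1$ at each vertex, so no moment condition is needed.

\textbf{Step 3.} Observables produce such harmonic functions as $\eta\downarrow0$, which forces the variance to vanish on the tree (Section~\ref{s:var}).

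\textbf{Step 4.} We transfer this to $G_N$ (Section~\ref{s:back}).

\textbf{Step 5.} For the converse, we show that \hyp{UNI} at a singular energy would produce almost invariant vectors, which expansion forbids (Section~\ref{s:conv}).

Theorem~\ref{t:loops} is proved separately in Section~\ref{s:loops}.

\section{Basic identities}

\subsection{Green functions on trees}
An oriented edge $e$ has an origin $o_e$, a terminus $t_e$ and a reversal $\hat e$. We write $e\rightsquigarrow e'$ if $o_{e'}=t_e$ and $e'\ne\hat e$. The \emph{branch} $\cT_e$ is the component of $t_e$ in $\cT\setminus\{o_e\}$. For $\gamma\notin\R$, put
\[
v_e^\gamma=-\cG^\gamma_{\{o_e\}}\delta_{t_e}\in\ell^2(\cT_e),\qquad \zeta_e^\gamma=v_e^\gamma(t_e),\qquad s_e^\gamma=|\Im\zeta_e^\gamma|.
\]
Replacing $\gamma$ by $\bar\gamma$ conjugates $v_e$, $\zeta_e$ and $\cG(x,y)$. We omit $\gamma$ when it is clear. The following standard formulas come from the resolvent identity, applied to the removal of finitely many edges; compare \cite[\S2.2]{AS}. First,
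\begin{equation}\label{e:rec}
\frac1{\zeta_e}=\gamma-W(t_e)-\sum_{e\rightsquigarrow e'}\zeta_{e'},\qquad
\frac{-1}{\cG(x,x)}=\gamma-W(x)-\sum_{o_e=x}\zeta_e.
\end{equation}
If $e_1,\dots,e_k$ is the path from $x$ to $y\ne x$, then
\begin{equation}\label{e:prod}
\cG(y,x)=\cG(x,y)=\cG(x,x)\zeta_{e_1}\cdots\zeta_{e_k},\qquad
\cG_{\{y\}}(x,x)=\cG(x,x)-\frac{\cG(x,y)^2}{\cG(y,y)}.
\end{equation}
If $B$ is a finite connected set containing $x$, then
\begin{equation}\label{e:vec}
v_e=\zeta_e\Big(\delta_{t_e}+\sum_{e\rightsquigarrow e'}v_{e'}\Big),\qquad
\cG\delta_x=\one_B\cG\delta_x+\sum_{e\text{ leaving }B}\cG(x,o_e)\,v_e.
\end{equation}

Let $\gamma=E+i\eta$ with $\eta>0$, and let $D=D^\gamma=\Im\cG^\gamma=\eta\,\cG^{\bar\gamma}\cG^\gamma$. Then $0\le\eta D\le1$ and $\eta\|v_e\|^2=s_e=-\Im\zeta_e$. Taking imaginary parts in \eqref{e:rec} gives
\begin{equation}\label{e:im}
s_e=|\zeta_e|^2\Big(\eta+\sum_{e\rightsquigarrow e'}s_{e'}\Big),\qquad
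D(x,x)=|\cG(x,x)|^2\Big(\eta+\sum_{o_e=x}s_e\Big).
\end{equation}

For the converse we shall need the inequality
\begin{equation}\label{e:kac}
D(x,x)D(y,y)-D(x,y)^2\le\tfrac14\qquad(x\sim y).
\end{equation}
To prove it, let $e=(x,y)$. The block of $\cG$ on $\{x,y\}$ is the inverse of $L=\left(\begin{smallmatrix}-1/\zeta_{\hat e}&1\\1&-1/\zeta_e\end{smallmatrix}\right)$. The left side of \eqref{e:kac} therefore equals $\det(\Im L)/|\det L|^2=s_es_{\hat e}/|1-\zeta_e\zeta_{\hat e}|^2$, and
\[
|1-\zeta_e\zeta_{\hat e}|\ge|\zeta_e|\Im(\zeta_e^{-1}-\zeta_{\hat e})=\frac{s_e}{|\zeta_e|}+|\zeta_e|s_{\hat e}\ge2\sqrt{s_es_{\hat e}}.
\]

\subsection{Boundary values}
Let $\rho_s$ be the expectation of the singular part of $\mu_o$; note that $\rho_s$ need not itself be singular. By unimodularity, $\cH$ almost surely has purely absolutely continuous spectrum in $I$ if and only if $\rho_s(I)=0$. A prime denotes the density of the absolutely continuous part of a measure.

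\begin{lem}\label{l:bv}
Lebesgue-almost every $E$ is regular and satisfies
\begin{equation}\label{e:fatou}
\lim_{\eta\downarrow0}\IE D^{E+i\eta}(o,o)=\pi\rho'(E)=\IE\Im\cG^{E+i0}(o,o)+\pi\rho_s'(E)<\infty.
\end{equation}
If $\rho_s(I)=0$, then Lebesgue-almost every $E\in I$ satisfies either \hyp{AC} or $\rho'(E)=0$, and $\rho$-almost every $E\in I$ satisfies \hyp{AC}.
\end{lem}

\begin{proof}
For a fixed tree, the functions $\cG_F^\gamma(x,x)$ form a countable family of nonzero Herglotz functions. Each has finite nonzero boundary values almost everywhere, so Fubini's theorem gives regularity. The absolutely continuous part of $\mu_o$ has density $\pi^{-1}\Im\cG^{E+i0}(o,o)$. Thus \eqref{e:fatou} follows from Fubini's theorem and from Fatou's theorem on Poisson integrals. If $\rho_s(I)=0$, then $\rho_s'=0$ almost everywhere on $I$, and $\rho$ is absolutely continuous on $I$.
\end{proof}

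At a regular energy, every $\zeta_e$ and every $\cG(x,y)$ has a finite nonzero boundary value, and \eqref{e:rec}, \eqref{e:prod} and \eqref{e:im} remain valid with $\eta=0$.

\section{Step 1: Open edges and junctions}\label{s:open}

In this section and the next we assume \hyp{BSCT} and \hyp{AEXP}. We fix a regular $E$ with $\IP(\Im\cG^{E+i0}(o,o)>0)>0$, and evaluate all Green functions at $E+i0$.

Call an oriented edge $e$ \emph{open} if $s_e>0$, and \emph{closed} otherwise. By \eqref{e:im}, $e$ is open if and only if $e\rightsquigarrow e'$ for some open $e'$. Hence an open edge starts an infinite non-backtracking path of open edges. Moreover, whether an infinite non-backtracking path is open depends only on the end of $\cT$ that it defines, so we may speak of open ends. A \emph{junction} is a vertex that is the origin of at least three open edges. Every edge pointing towards a junction is open.

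\begin{lem}\label{l:junction}
Almost surely:
\begin{enumerate}[\rm(i)]
\item $\Im\cG(x,x)>0$ for all $x$;
\item there is a junction;
\item if $e$ is open and $o_e$ is a junction, then $\cT_e$ contains a junction.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{e:im}, $\Im\cG(x,x)>0$ if and only if $\cT$ has an open end. This event does not depend on $x$ and has positive probability. By ergodicity (Lemma~\ref{l:exp}) it has probability one.

(ii) Otherwise, by ergodicity, there is almost surely no junction. The median of three open ends is a junction, so there are then one or two open ends. Let $S_x^n$ be the set of vertices within distance $n$ of $x$ on the paths from $x$ to these ends. Then $|S_x^n|\ge n$, and $|S_x^n\triangle S_y^n|\le4$ for $x\sim y$. The normalized indicator functions of these sets contradict Lemma~\ref{l:amen}.

(iii) Let each vertex send unit mass to its nearest junction, when that junction is unique. If the infinite branch $\cT_e$ contains no junction, then $o_e$ receives infinite mass. By the mass transport principle \eqref{e:mtp}, this has probability zero.
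\end{proof}

\section{Step 2: A Liouville theorem}\label{s:liou}

The notion of a \emph{$c$-expanding} law, which is the limiting form of \hyp{AEXP}, is defined in Appendix~\ref{s:app}.

\begin{prp}\label{p:liou}
Let $\theta$ be one of the three functions $\theta_e=1$, $\theta_e=\zeta_e/\bar\zeta_e$, $\theta_e=\bar\zeta_e/\zeta_e$. Let $\IQ$ be a unimodular $c$-expanding law of $(\cT,o,W,h)$ with marginal $\IP$, where $h$ is a complex function on oriented edges with $|h|\le1$. Suppose that almost surely
\begin{equation}\label{e:harm}
s_eh_e=\theta_e|\zeta_e|^2\sum_{e\rightsquigarrow e'}s_{e'}h_{e'}\qquad\text{for all }e.
\end{equation}
Then there is a deterministic $\kappa$ such that, almost surely, $h_e=\kappa$ on all open edges. In the second and third cases, $\kappa=0$.
\end{prp}

\begin{proof}
(a) \emph{A Dirichlet identity.} For distinct edges $e,e'$ with the same origin $x$, put
\[
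m(e,e')=|\cG(x,x)|^2s_es_{e'},\qquad m(e)=\sum_{e'\ne e}m(e,e')=\frac{|\cG(x,x)|^2}{|\zeta_{\hat e}|^2}\,s_es_{\hat e}.
\]
The last equality is \eqref{e:im} for $\hat e$. By \eqref{e:prod} we have $\cG(o_e,o_e)\zeta_e=\cG(t_e,t_e)\zeta_{\hat e}$, so $m(e)=m(\hat e)$. Using \eqref{e:im} again,
\begin{equation}\label{e:mass}
\sum_{o_e=x}m(e)\le|\cG(x,x)|^2\Big(\sum_{o_e=x}s_e\Big)^2=\frac{(\Im\cG(x,x))^2}{|\cG(x,x)|^2}\le1.
\end{equation}
Equation \eqref{e:harm} for $\hat e$ gives $\sum_{e'\ne e}m(e,e')h_{e'}=m(e)\bar\theta_{\hat e}h_{\hat e}$. Expanding the square and using the symmetry of $m(e,e')$, we obtain
\[
\sum_{\substack{e\ne e'\\o_e=o_{e'}=o}}m(e,e')\,\big|h_{e'}-\bar\theta_{\hat e}h_{\hat e}\big|^2
=\sum_{o_e=o}m(e)|h_e|^2-\sum_{o_e=o}m(\hat e)|h_{\hat e}|^2.
\]
The two sums on the right are at most $1$ by \eqref{e:mass}, and they have the same expectation by \eqref{e:mtp}. So the left side vanishes almost surely, at the root and hence at every vertex. In other words,
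\begin{equation}\label{e:rigid}
h_f=\theta_fh_{f'}\qquad\text{whenever }f\rightsquigarrow f'\text{ and both }\hat f,\ f'\text{ are open}.
\end{equation}

(b) \emph{Propagation from a junction.} Let $x$ be a junction. Given two open edges with origin $x$, choose a third one $e$ and apply \eqref{e:rigid} with $f=\hat e$. This shows that $h$ takes a single value $h(x)$ on the open edges with origin $x$. Since edges pointing towards $x$ are open, \eqref{e:rigid} applies along every open path starting at $x$.

Suppose that $\theta\equiv1$ or that $h(x)=0$. Then $z_e=s_e(h_e-h(x))$ vanishes on all edges pointing away from $x$, and it satisfies $z_e=\theta_e|\zeta_e|^2\sum_{e\rightsquigarrow e'}z_{e'}$. By induction on $d(t_e,x)$, it also vanishes on edges pointing towards $x$. Thus $h=h(x)$ on all open edges. When $\theta\equiv1$, this common value does not depend on the root, so it is deterministic by ergodicity.

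(c) \emph{The phases.} It remains to exclude $h(x)\ne0$ in the second and third cases. Let $e$ be an open edge with origin $x$, and follow open edges starting from $e$. At a vertex that is not a junction there is exactly one open continuation, because the way back is open. Every junction in $\cT_e$ is reached from $x$ by an open path. So by Lemma~\ref{l:junction}(iii) we meet a first junction $y=y_e$, after a path $e=e_1,\dots,e_k$. All edges leaving this path at an interior vertex are closed.

Applying \eqref{e:rigid} in both directions gives
\[
h(x)=\theta_{e_1}\cdots\theta_{e_k}h(y),\qquad h(y)=\theta_{\hat e_k}\cdots\theta_{\hat e_1}h(x).
\]
If $h(x)\ne0$, the product of these $2k$ phases is $1$. This means that the number
\[
r=\prod_{l=1}^k\zeta_{e_l}\zeta_{\hat e_l}=\frac{\cG(x,y)^2}{\cG(x,x)\cG(y,y)}
\]
is real. By \eqref{e:prod} and regularity, $\cG_{\{y\}}(x,x)=(1-r)\cG(x,x)$ is a nonzero real multiple of $\cG(x,x)$.

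Let $F=\{y_e:\ o_e=x,\ e\text{ open}\}$. Removing $y_e$ affects only the term of index $e$ in the second formula of \eqref{e:rec}. Hence
\[
\frac1{\cG_F(x,x)}-\frac1{\cG(x,x)}=\sum_{y\in F}\Big(\frac1{\cG_{\{y\}}(x,x)}-\frac1{\cG(x,x)}\Big),
\]
and $\cG(x,x)/\cG_F(x,x)$ is real.

On the other hand, $\cG_F(x,x)$ is real. To see this, apply \eqref{e:rec} in $\cT\setminus F$ along each of the paths above, from its far end back to $x$. The closed side branches do not meet $F$ and contribute real terms, and regularity ensures that every value obtained is finite and nonzero. We conclude that $\cG(x,x)$ is real, which contradicts Lemma~\ref{l:junction}(i).
\end{proof}

\section{Step 3: The quantum variance on the tree}\label{s:var}

For a unimodular law we write $\tau(X)=\IE\la\delta_o,X\delta_o\ra$. This is a trace on equivariant bounded operators (Appendix~\ref{s:app}).

\begin{prp}\label{p:var}
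Assume \hyp{BSCT} and \hyp{AEXP}, and let $E$ satisfy \hyp{AC}. Let $\eta_n\downarrow0$ and $D_n=D^{E+i\eta_n}$. Let $\IQ_n$ be unimodular $c$-expanding laws of $(\cT,o,W,K)$ with marginal $\IP$ and with $K\in\sK_R$. If their traces satisfy $\tau_n(KD_n)=0$, then
\[
\eta_n\tau_n(K^*D_nKD_n)\longrightarrow0.
\]
\end{prp}

\begin{proof}
It suffices to prove convergence along a subsequence of any given subsequence. For $\sigma,\sigma'\in\{+,-\}$, put $\gamma_\sigma=E+\sigma i\eta_n$ and
\[
h_e^{\sigma\sigma'}=\frac{\eta_n\la v_e^{\gamma_\sigma},Kv_e^{\gamma_{\sigma'}}\ra}{s_e^{\gamma_+}},\qquad\text{so that }|h_e^{\sigma\sigma'}|\le1.
\]
In this proof, $s_e$, $\zeta_e^\sigma$ and $\cG^\sigma(x,y)$ denote the boundary values at $E+\sigma i0$. The symbol $o(1)$ stands for a quantity bounded, uniformly in $K\in\sK_R$, by a function of $(\cT,o,W)$ and $n$ that tends to zero $\IP$-almost surely.

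(a) \emph{Distinct branches decouple.} Each entry of $v_e^{\gamma_\sigma}$ has a finite limit. If $\cT_e$ and $\cT_{e'}$ are disjoint, then $\la v_e,Kv_{e'}\ra$ involves only finitely many entries, because $K$ has range $R$. It is therefore $o(1)$ after multiplication by $\eta_n$. The same holds if one of the two vectors is replaced by some $\delta_x$. So the first identity in \eqref{e:vec} gives
\begin{equation}\label{e:approx}
s_eh_e^{\sigma\sigma'}=\overline{\zeta_e^\sigma}\,\zeta_e^{\sigma'}\sum_{e\rightsquigarrow e'}s_{e'}h_{e'}^{\sigma\sigma'}+o(1).
\end{equation}
Let $B$ be the ball of radius $R$ about $o$. For $x\in B$, the second identity in \eqref{e:vec} gives
\begin{equation}\label{e:Y}
Y^{\sigma\sigma'}(x):=\eta_n\la\cG^{\gamma_\sigma}\delta_x,K\cG^{\gamma_{\sigma'}}\delta_o\ra
=\sum_{e\text{ leaving }B}\overline{\cG^\sigma(x,o_e)}\,\cG^{\sigma'}(o,o_e)\,s_eh_e^{\sigma\sigma'}+o(1).
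\end{equation}
The same computation with the identity in place of $K$ gives, for either sign $\sigma$,
\begin{equation}\label{e:Y1}
D_n(x,o)=\sum_{e\text{ leaving }B}\overline{\cG^\sigma(x,o_e)}\,\cG^\sigma(o,o_e)\,s_e+o(1).
\end{equation}

(b) \emph{Passage to the real axis.} Under $\IQ_n$, mark the tree with the four functions $h^{\sigma\sigma'}$ and with the boundary values $\zeta_e^+$. The resulting laws are unimodular and $c$-expanding. They are tight, since the $h^{\sigma\sigma'}$ are bounded and the law of $(\cT,o,W,\zeta^+)$ does not depend on $n$. Pass to a weak limit $\IQ$. It is unimodular, and it is $c$-expanding by Lemma~\ref{l:exp}. The law of $(\cT,o,W,\zeta^+)$ is unchanged, so under $\IQ$ the marks $\zeta^+$ are still the boundary values attached to $(\cT,W)$.

The sum over $o_e=o$ of the absolute errors in \eqref{e:approx} is a continuous function of the marked tree. It tends to zero in $\IQ_n$-probability, so it vanishes $\IQ$-almost surely. By unimodularity, each $h^{\sigma\sigma'}$ then satisfies \eqref{e:harm} under $\IQ$, with $\theta_e=\overline{\zeta_e^\sigma}\zeta_e^{\sigma'}/|\zeta_e^+|^2$. Proposition~\ref{p:liou} provides constants $\kappa^{\sigma\sigma'}$ of modulus at most $1$, with $\kappa^{+-}=\kappa^{-+}=0$, such that
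\[
\sum_{e\text{ leaving }B}s_e\,|h_e^{\sigma\sigma'}-\kappa^{\sigma\sigma'}|=0\qquad\IQ\text{-almost surely}.
\]
This sum is also continuous, so it tends to zero in $\IQ_n$-probability. Comparing \eqref{e:Y} with \eqref{e:Y1}, we find that
\[
\sum_{x\in B}\big|Y^{\sigma\sigma'}(x)-\kappa^{\sigma\sigma'}D_n(x,o)\big|\longrightarrow0\qquad\text{in }\IQ_n\text{-probability}.
\]
Since $2iD_n=\cG^{\gamma_+}-\cG^{\gamma_-}$, we have $\eta_n(D_nKD_n)(x,o)=\frac14\sum_{\sigma,\sigma'}\sigma\sigma'Y^{\sigma\sigma'}(x)$. Put $\kappa=(\kappa^{++}+\kappa^{--})/4$. As $K\delta_o$ is supported in $B$,
\[
Z_n:=\la K\delta_o,(\eta_nD_nKD_n-\kappa D_n)\delta_o\ra\longrightarrow0\qquad\text{in }\IQ_n\text{-probability}.
\]

(c) \emph{Expectations.} From $\|\eta_nD_n^{1/2}KD_n^{1/2}\|\le1$ we get
\[
|Z_n|\le2\,\|D_n^{1/2}K\delta_o\|\,D_n(o,o)^{1/2}.
\]
The trace property gives $\IE_n\|D_n^{1/2}K\delta_o\|^2=\tau_n(D_n^{1/2}KK^*D_n^{1/2})\le\IE D_n(o,o)$. So for every $\eps>0$,
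\[
\IE_n|Z_n|\le\eps+2\big(\IE D_n(o,o)\big)^{1/2}\big(\IE_n\big[D_n(o,o)\one_{|Z_n|>\eps}\big]\big)^{1/2}.
\]
By \hyp{AC} and Scheff\'e's lemma, $D_n(o,o)$ converges in $L^1(\IP)$, and is thus uniformly integrable. Hence $\IE_n|Z_n|\to0$. Finally, $\IE_nZ_n=\eta_n\tau_n(K^*D_nKD_n)$, because $\tau_n(K^*D_n)=\overline{\tau_n(KD_n)}=0$.
\end{proof}

\section{Step 4: Back to the finite graphs}\label{s:back}

\subsection{A single energy}
We first express \hyp{UNI} in terms of the tree. Put
\[
\phi_\eta=\frac{D^{E+i\eta}(o,o)}{\IE D^{E+i\eta}(o,o)}.
\]

\begin{lem}\label{l:uni}
Under \hyp{BSCT}, property \hyp{UNI} holds at $E$ if and only if
\begin{equation}\label{e:uni}
\lim_{M\to\infty}\limsup_{\eta\downarrow0}\Big(\IE\big[\phi_\eta\one_{\phi_\eta>M}\big]+\IP(\phi_\eta<1/M)\Big)=0.
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi(x)=N\la\one_{\{x\}}\ra_{E+i\eta}$. For fixed $\eta$, Lemma~\ref{l:conv} shows that $\Phi$ stays bounded as $N\to\infty$ and that its empirical law converges to the law of $\phi_\eta$. The set $\{\Phi>M\}$ has at most $N/M$ elements, and $\la\one_{\{\Phi<1/M\}}\ra_{E+i\eta}\le1/M$. Applying \hyp{UNI} to these two sets gives \eqref{e:uni}. The other direction follows from the bounds
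\[
\la\one_\Lambda\ra_{E+i\eta}\le\frac{M|\Lambda|}N+\frac1N\sum_{\Phi(x)>M}\Phi(x),\qquad
\frac{|\Lambda|}N\le M\la\one_\Lambda\ra_{E+i\eta}+\frac{|\{\Phi<1/M\}|}N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Under \hyp{AC}, $\phi_\eta$ converges in $L^1(\IP)$. The limit is almost surely positive by Lemma~\ref{l:junction}(i). This gives \eqref{e:uni}, and hence \hyp{UNI}.

With $K^0=K-\la K\ra_\gamma$, definition \eqref{e:var} reads
\begin{equation}\label{e:vartr}
\Var_\gamma(K)=\frac{\eta\tr(K^{0*}D_N^\gamma K^0D_N^\gamma)}{\tr D_N^\gamma}.
\end{equation}
Suppose that \hyp{QE} fails. Then there are $R$, $\eps>0$ and $\eta_n\downarrow0$ such that, for each $n$, we have $\Var_{E+i\eta_n}(K_N)\ge\eps$ for infinitely many $N$ and suitable $K_N\in\sK_R$. For each $n$, let $\IQ_n$ be a subsequential local weak limit of $(G_N,W_N,K_N^0/2)$ along these $N$. By Lemmas~\ref{l:conv} and \ref{l:exp}, the laws $\IQ_n$ satisfy the hypotheses of Proposition~\ref{p:var}, and
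\[
\eta_n\tau_n(K^*D_nKD_n)\ge\tfrac\eps4\,\IE D_n(o,o).
\]
The right side has a positive limit by \hyp{AC}, a contradiction. The argument is unchanged if the sequence of graphs depends on $n$, as long as $\IP$ and $c$ do not. This proves the assertion about the rate.
\end{proof}

\subsection{An interval of energies}
Since $|\partial_E\log w_j|\le1/\eta$, differentiating \eqref{e:av} gives
\begin{equation}\label{e:lip}
|\partial_E\la K\ra_{E+i\eta}|\le2/\eta\qquad(\|K\|\le1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:interval}]
Each term of the sum is at most $4$, the empirical law of the eigenvalues converges to $\rho$, and $\rho$ has no atom in $I$. We may therefore restrict the sum to a compact interval $J$ in the interior of $I$. Let $J'$ be a compact neighbourhood of $J$ in the interior of $I$, and put
\[
U_N(E,\eta)=\sup_{K\in\sK_R}\frac1{\eta N}\sum_{|\lambda_j-E|\le\eta}\big|\la\psi_j,K\psi_j\ra-\la K\ra_{E+i\eta}\big|^2\le\frac4\eta.
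\]
Fix $\eps\in(0,1)$. For each $j$, use \eqref{e:lip} and average over $E\in[\lambda_j-\eps\eta,\lambda_j+\eps\eta]$. For small $\eta$ and all $K\in\sK_R$, this yields
\begin{equation}\label{e:avE}
\frac1N\sum_{\lambda_j\in J}\big|\la\psi_j,K\psi_j\ra-\la K\ra_{\lambda_j+i\eta}\big|^2\le8\eps^2+\frac1\eps\int_{J'}U_N(E,\eta)\,\dd E.
\end{equation}
The function $U=\limsup_NU_N$ satisfies the two bounds
\[
U(E,\eta)\le\frac{4\rho([E-\eta,E+\eta])}\eta,\qquad
U(E,\eta)\le4\,\IE D^{E+i\eta}(o,o)\,\limsup_N\sup_K\Var_{E+i\eta}(K).
\]
By Lemma~\ref{l:bv} and Theorem~\ref{t:energy}, one of them tends to zero for almost every $E\in J'$. The first bound converges in $L^1(J')$, because $\rho$ is absolutely continuous on $I$. Hence $\int_{J'}U(E,\eta)\,\dd E\to0$. In \eqref{e:avE}, let $N\to\infty$ using Fatou's lemma, then $\eta\downarrow0$, and then $\eps\downarrow0$.
\end{proof}

\subsection{The two examples}
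\begin{proof}[Proof of Corollary~\ref{c:and}]
By the bounded differences inequality and the Borel--Cantelli lemma, \hyp{BSCT} holds almost surely, with the Anderson model on the regular tree as limit. By \eqref{e:rec}, $\cG^{E+i\eta}(o,o)=(W(o)-\Sigma_\eta)^{-1}$, where $\Sigma_\eta$ is independent of $W(o)$. By Lemma~\ref{l:junction}(i), $\Sigma_\eta$ converges almost surely to a point of the open upper half-plane. So the average of $\Im\cG^{E+i\eta}(o,o)$ over $W(o)$ converges to the average of its boundary value. These averages are at most $\pi$ times the supremum of the density. Dominated convergence gives \hyp{AC}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:er}]
The giant component converges locally, in probability, to the Poisson Galton--Watson tree conditioned to survive. By \cite{LM}, for each $\alpha>0$ there is $\delta>0$ such that, with high probability, every partition of the giant component into two parts of size at least $\alpha n$ is crossed by at least $\delta n$ edges. With high probability the sum of the squared degrees is $O(n)$, so the Cauchy--Schwarz inequality gives \hyp{AEXP} with a deterministic function $c$.

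For $d$ large, Arras and Bordenave \cite[\S2 and the proof of Theorem 1]{AB} construct a Borel set $B$ with $\rho(B)\ge1-\eps$ on which $\IE|\cG^{E+i\eta}(o,o)|^2$ stays bounded as $\eta\downarrow0$. This bound implies that $\rho$ is absolutely continuous on $B$ and that $\Im\cG^{E+i\eta}(o,o)$ is uniformly integrable. Thus \hyp{AC} holds on $B$ outside a $\rho$-null set, which we remove. Every subsequence has a further subsequence along which \hyp{BSCT} and \hyp{AEXP} hold almost surely. Theorem~\ref{t:energy} applies there with deterministic rates, which gives the statements in probability.
\end{proof}

\section{Step 5: From spatial to spectral delocalization}\label{s:conv}

We prove Theorem~\ref{t:iff}. The implication (i)$\Rightarrow$(ii) follows from Lemma~\ref{l:bv} and Theorem~\ref{t:energy}. Assume (ii), and let $S\subset I$ be a Borel set with $\rho(I\setminus S)=0$ on which \hyp{QE} and \hyp{UNI} hold.

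\subsection{Expansion is necessary}
If \hyp{AEXP} fails, there are $\alpha>0$ and, along a subsequence, sets $\Lambda_N$ with $\alpha N\le|\Lambda_N|\le(1-\alpha)N$ and $|\partial\Lambda_N|=o(N)$. Fix $E\in S$, let $\gamma=E+i\eta$, and put $a=\one_{\Lambda_N}-\la\one_{\Lambda_N}\ra_\gamma$. Apply \hyp{UNI} to $\Lambda_N$ and to its complement. We obtain $\delta>0$ such that $|a|\ge\delta$ everywhere, for all small $\eta$ and then all large $N$.

The commutator $[H_N,a]$ has rank at most $2|\partial\Lambda_N|$. Hence $[D_N^\gamma,a]$ has rank $o(N)$, and its norm is at most $2/\eta$. For fixed $\eta$, it follows that
\[
\tr(aD_N^\gamma aD_N^\gamma)=\tr\big(a^2(D_N^\gamma)^2\big)+o(N)\ge\delta^2\tr\big((D_N^\gamma)^2\big)+o(N).
\]
Let $w(\lambda)=\eta^2/((\lambda-E)^2+\eta^2)$ and $F(\eta)=\int w\,\dd\rho$. By \eqref{e:vartr} and \hyp{QE}, we get $\int w^2\dd\rho=o(F(\eta))$ as $\eta\downarrow0$. Since $\eta\,\partial_\eta w=2w-2w^2$, this says that $\eta F'(\eta)/F(\eta)\to2$. Therefore
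\[
\rho([E-\eta,E+\eta])\le2F(\eta)=O(\eta^{3/2}).
\]
The set of points where the symmetric derivative of $\rho$ vanishes is $\rho$-null. So $\rho(S)=0$, contrary to $\rho(I)>0$. This proves \hyp{AEXP}.

\subsection{Absolute continuity is necessary}
Let $E\in S$. We claim that
\begin{equation}\label{e:bdd}
\limsup_{\eta\downarrow0}\IE D^{E+i\eta}(o,o)<\infty.
\end{equation}
Otherwise, by \eqref{e:uni}, there are $\gamma_n=E+i\eta_n$ such that $D^{\gamma_n}(o,o)\to\infty$ in probability. After passing to a subsequence, almost surely $D^{\gamma_n}(x,x)\to\infty$ for every $x$. Consider the unit vectors $u_x^n=|\cG^{\gamma_n}\delta_x|/\|\cG^{\gamma_n}\delta_x\|$, where the modulus is taken entrywise. For $x\sim o$, inequality \eqref{e:kac} gives
\[
\la u_o^n,u_x^n\ra^2\ge\frac{D^{\gamma_n}(o,x)^2}{D^{\gamma_n}(o,o)D^{\gamma_n}(x,x)}\ge1-\frac1{4D^{\gamma_n}(o,o)D^{\gamma_n}(x,x)}\longrightarrow1.
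\]
This contradicts Lemma~\ref{l:amen}, and proves \eqref{e:bdd}.

The singular part of a measure is carried by the points where its Poisson integral tends to infinity. Since $\rho_s\le\rho$, \eqref{e:bdd} shows that $\rho_s$ is absolutely continuous on $S$. By \eqref{e:bdd} and \eqref{e:uni}, the variables $D^{E+i\eta}(o,o)$ are uniformly integrable as $\eta\downarrow0$, for every $E\in S$. Then \eqref{e:fatou} gives $\rho_s'=0$ almost everywhere on $S$. Thus $\rho_s(I)=\rho_s(S)=0$, which completes the proof of Theorem~\ref{t:iff}.\qed

\section{Graphs with short loops}\label{s:loops}

We prove Theorem~\ref{t:loops}, keeping the notation $\cG$, $D$, $\rho$, $\tau$ for the limit $(G,o,W,K)$. Treating real and imaginary parts separately, we may assume that $K_N$ is self-adjoint. Let $P_{ac}$ be the projection onto the absolutely continuous subspace $\mathscr H_{ac}$ of $\cH$, and let $\mathscr C_x$ be the cyclic subspace generated by $P_{ac}\delta_x$.

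We use the scattering theory of a rank-one perturbation $\cH'=\cH+t\la\delta_x,\cdot\ra\delta_x$ with $t\ne0$; see \cite[Chapter 6]{Y}. The strong limits $\Omega_\pm=\lim_{s\to\pm\infty}e^{is\cH'}e^{-is\cH}$ exist on $\mathscr H_{ac}$ and map it unitarily onto the absolutely continuous subspace of $\cH'$. The operator $\mathcal S=\Omega_+^*\Omega_-$ is the identity on $\mathscr H_{ac}\ominus\mathscr C_x$. On $\mathscr C_x$ it is the function of $\cH$ given by
\[
\lambda\longmapsto\frac{1+t\,\overline{\cG^{\lambda+i0}(x,x)}}{1+t\,\cG^{\lambda+i0}(x,x)}.
\]
This function differs from $1$ wherever $\Im\cG^{\lambda+i0}(x,x)>0$, so
\begin{equation}\label{e:ker}
\ker(\mathcal S-1)=\mathscr H_{ac}\ominus\mathscr C_x.
\end{equation}

(a) \emph{The time average preserves each $\mathscr C_x$.} Let $A_T=\frac1T\int_0^Te^{is\cH}Ke^{-is\cH}\,\dd s$. Conjugation by $e^{is\cH}$ is a strongly continuous unitary group for the norm $\|X\|_2=\tau(X^*X)^{1/2}$. By the mean ergodic theorem, $A_T$ converges in this norm to the same limit $X$ as $T\to+\infty$ and as $T\to-\infty$. The operator $X$ is equivariant and self-adjoint, has norm at most $1$, and commutes with $\cH$. Along some deterministic sequence $T_n\to\infty$ we have $A_{\pm T_n}\delta_o\to X\delta_o$ almost surely. By unimodularity, $A_{\pm T_n}\to X$ strongly, almost surely.

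Fix a typical $(G,K)$ and a vertex $x$. Resampling $W(x)$ preserves the law of $W$. So for almost every $W$ there is $t\ne0$ such that the time averages of $K$ under $\cH'$ also converge strongly, along both $T_n$ and $-T_n$, to one operator $X'$ commuting with $\cH'$. For $\varphi\in\mathscr H_{ac}$ we have $\|e^{-is\cH'}\Omega_\pm\varphi-e^{-is\cH}\varphi\|\to0$ as $s\to\pm\infty$. Hence $\Omega_\pm^*X'\Omega_\pm=X$ on $\mathscr H_{ac}$, that is, $X'\Omega_\pm=\Omega_\pm X$. It follows that $X$ commutes with $\mathcal S$. By \eqref{e:ker}, $X$ preserves $\mathscr C_x$. As this subspace is cyclic,
\[
XP_{ac}\delta_x=b_x(\cH)P_{ac}\delta_x
\]
for some real function $b_x$ with $|b_x|\le1$. We set $b_x(\lambda)=0$ where $\Im\cG^{\lambda+i0}(x,x)=0$.

(b) \emph{The functions $b_x$ coincide.} Let $x\sim y$. Computing $\la\delta_y,f(\cH)XP_{ac}\delta_x\ra$ in two ways, for bounded $f$, we obtain
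\begin{equation}\label{e:bxy}
(b_x(\lambda)-b_y(\lambda))\Im\cG^{\lambda+i0}(x,y)=0\qquad\text{for almost every }\lambda.
\end{equation}
The function $\cG^\gamma(x,y)$ is a difference of Herglotz functions. It is not identically zero, since $\la\delta_x,\cH\delta_y\ra=1$. Its boundary values are therefore nonzero almost everywhere. Adding $t$ to $W(x)$ divides both $\cG(x,x)$ and $\cG(x,y)$ by $1+t\cG(x,x)$. This preserves the condition $\Im\cG^{\lambda+i0}(x,x)>0$. Under that condition, the new value of $\cG^{\lambda+i0}(x,y)$ is real for at most one $t$. Since $W(x)$ has no atoms, Fubini's theorem shows that almost surely, for almost every $\lambda$,
\[
\Im\cG^{\lambda+i0}(x,x)>0\ \Longrightarrow\ \Im\cG^{\lambda+i0}(x,y)\ne0\ \Longrightarrow\ \Im\cG^{\lambda+i0}(y,y)>0.
\]
The second implication holds because $D\ge0$. The roles of $x$ and $y$ can be exchanged, so \eqref{e:bxy} gives $b_x=b_y$ almost everywhere. Thus $b_o\in L^1_{\rm loc}(\R)$ does not depend on the root. By ergodicity it is a deterministic function $b$, and
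\[
X\one_I(\cH)=b(\cH)\one_I(\cH).
\]

(c) \emph{Conclusion.} Put $f_\eta(\lambda)=\tau(KD^{\lambda+i\eta})/\tau(D^{\lambda+i\eta})$. By Lemma~\ref{l:conv} and \eqref{e:lip}, $\la K_N\ra_{\lambda+i\eta}\to f_\eta(\lambda)$ locally uniformly in $\lambda$. The signed measure $J\mapsto\tau(K\one_J(\cH))=\tau(X\one_J(\cH))$ equals $b\rho$ on $I$. By Fatou's theorem, $f_\eta\to b$ at $\rho$-almost every point of $I$.

Let $\chi$ be continuous with compact support in $I$ and $0\le\chi\le1$. Let $A_{T,N}$ be the time average of $K_N$ under $H_N$. It has the same diagonal entries as $K_N$ in the basis $(\psi_j)$, so
\[
\frac1N\sum_j\chi(\lambda_j)^2\big|\la\psi_j,K_N\psi_j\ra-f_\eta(\lambda_j)\big|^2\le\frac1N\big\|(A_{T,N}-f_\eta(H_N))\chi(H_N)\big\|_{HS}^2.
\]
By Lemma~\ref{l:conv}, the right side tends to $\|(A_T-f_\eta(\cH))\chi(\cH)\|_2^2$ as $N\to\infty$. As $T\to\infty$, this tends to $\int\chi^2|b-f_\eta|^2\dd\rho$, which vanishes as $\eta\downarrow0$. Since $\rho$ has no atom in $I$, we conclude by letting $\chi$ increase to the indicator function of the interior of $I$.\qed

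\appendix
\section{Benjamini--Schramm limits}\label{s:app}

\subsection{Generalities}
We refer to \cite{AL} for the facts in this subsection. A \emph{marking} of a graph assigns to its vertices, or to its ordered pairs of vertices, values in a Polish space. Connected locally finite rooted marked graphs converge if, for every radius, their balls about the root are eventually isomorphic to the limiting ball, with marks that converge. The \emph{local weak limit} of a sequence of finite marked graphs is the weak limit of the laws obtained by choosing the root uniformly. Adding marks with values in a compact set preserves tightness.

Finite graphs with a uniform root are \emph{unimodular}: they satisfy the mass transport principle
\begin{equation}\label{e:mtp}
\IE\sum_xF(o,x)=\IE\sum_xF(x,o)
\end{equation}
for every measurable isomorphism-invariant function $F\ge0$ of the marked graph and two vertices. Unimodularity passes to weak limits. It implies that a property holding almost surely at the root holds almost surely at every vertex.

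An object is \emph{equivariant} if it is a measurable function of the unrooted marked graph, compatible with isomorphisms. Under a unimodular law, the essentially bounded equivariant operators form a von Neumann algebra, on which $\tau(X)=\IE\la\delta_o,X\delta_o\ra$ is a faithful normal trace \cite[\S5]{AL}.

\subsection{Convergence of traces}
The next lemma is standard; compare \cite[Proposition 2.2]{B}.

\begin{lem}\label{l:conv}
Suppose that $(G_N,W_N,K_N)$, with $K_N\in\sK_R$, has a local weak limit $(G,o,W,K)$. Then almost surely $K\in\sK_R$, and $\cH$ is essentially self-adjoint on finitely supported functions. Let $X_N$ be a fixed product of factors $K_N$, $K_N^*$ and bounded continuous functions of $H_N$, and let $X$ be the same product in the limit. Then the empirical law of $X_N(x,x)$ converges to the law of $X(o,o)$. In particular, $\frac1N\tr X_N\to\tau(X)$.
\end{lem}

\begin{proof}
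The bound $\|K\|\le1$ can be checked on finite balls, so it passes to the limit. Let $\Pi$ be the projection onto $\ker(\cH^*\mp i)$. Let $\Pi_k$ be the projection onto functions supported where $\deg+|W|\le k$. Since $\Pi_k\cH\Pi_k$ is bounded and symmetric, the ranges of $\Pi$ and $\Pi_k$ intersect trivially. Hence $\tau(\Pi)\le1-\tau(\Pi_k)\to0$, and $\Pi=0$.

By Skorokhod's theorem we may assume that the rooted marked graphs converge almost surely. After identifying larger and larger balls, $H_N\varphi\to\cH\varphi$ for finitely supported $\varphi$, and likewise for $K_N$ and $K_N^*$. These $\varphi$ form a core, so $f(H_N)\to f(\cH)$ strongly for bounded continuous $f$ \cite[Theorems VIII.20 and VIII.25]{RS}. Products of uniformly bounded, strongly convergent operators converge strongly.
\end{proof}

\subsection{Expansion in the limit}
For an event $\cE$, let $\partial\cE$ be the event that $\cE$ fails at the root but holds at one of its neighbours. A law $\IQ$ is \emph{$c$-expanding} if $\IQ(\partial\cE)\ge c(\alpha)$ whenever $\alpha<\IQ(\cE)<1-\alpha$. Such a law is ergodic, since an event that does not depend on the root has empty boundary. The property is preserved when marks are forgotten or equivariant marks are added.

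\begin{lem}\label{l:exp}
A weak limit of unimodular $c$-expanding laws is $c$-expanding. Under \hyp{AEXP}, every subsequential local weak limit of markings of $G_N$ is $c$-expanding.
\end{lem}

\begin{proof}
Let $\IQ_n\to\IQ$ be a sequence of either kind, and let $\alpha<\IQ(\cE)<1-\alpha$. Choose continuous functions $f_k$ converging to $\one_\cE$ $\IQ$-almost surely. By unimodularity, the convergence holds for every position of the root. For large $k$, the open sets $\{f_k>1/2\}$ and $\{f_k<1/2\}$ have $\IQ$-measure greater than $\alpha$. They then have $\IQ_n$-measure greater than $\alpha$ for large $n$. The event $\partial\{f_k>1/2\}$ is contained in the closed set
\[
\mathcal F_k=\Big\{f_k(o)\le\tfrac12\le\max_{x\sim o}f_k(x)\Big\},
\]
where $f_k(x)$ is the value of $f_k$ with the root moved to $x$. Therefore $\IQ(\mathcal F_k)\ge\limsup_n\IQ_n(\mathcal F_k)\ge c(\alpha)$. Finally, $\one_{\mathcal F_k}\to\one_{\partial\cE}$ almost surely.
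\end{proof}

The last lemma uses a Gaussian construction of the kind introduced by Connes and Weiss \cite{CW}.

\begin{lem}\label{l:amen}
Under \hyp{BSCT} and \hyp{AEXP}, there is no sequence of equivariant families $(u_x^n)_{x\in\cT}$ of real unit vectors in $\ell^2(\cT)$ such that $\min_{x\sim o}\la u_o^n,u_x^n\ra\to1$ in probability. (An empty minimum is taken to be $1$.)
\end{lem}

\begin{proof}
Mark the vertices of $G_N$ with independent standard Gaussian variables $\xi_y$. For each $r$, only $o(N^2)$ pairs of vertices are within distance $r$, because the sizes of the balls are tight. So the empirical average of any bounded continuous local function has variance tending to zero. Consequently the law $\IQ$ obtained from $\IP$ by adding independent Gaussian marks is a subsequential local weak limit of markings of $G_N$. It is $c$-expanding by Lemma~\ref{l:exp}.

Suppose that the families $u^n$ exist. The event $\cE_n=\{\sum_yu_o^n(y)\xi_y>0\}$ has probability $1/2$. Two standard jointly Gaussian variables with correlation $r$ have opposite signs with probability $\pi^{-1}\arccos r$. Hence
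\[
\IQ(\partial\cE_n)\le\IE\min\Big(1,\frac1\pi\sum_{x\sim o}\arccos\la u_o^n,u_x^n\ra\Big)\longrightarrow0,
\]
which contradicts $\IQ(\partial\cE_n)\ge c(1/4)$.
\end{proof}

\end{document}
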